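\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\hf}{\tfrac12}
\newcommand{\E}{\mathbb E}
\newcommand{\sumh}{\mathop{{\sum}^{h}}}
\newcommand{\sumb}{\mathop{{\sum}^{\flat}}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\ff}{\mathfrak f}
\newcommand{\qq}{\mathfrak q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Symmetric square $L$-functions of a single prime level]{Non-vanishing of symmetric square $L$-functions of a single prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

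\begin{abstract}
We prove unconditionally that, for fixed even weight and every large prime $q$, the symmetric square $L$-function is positive at the central point for a positive proportion of the newforms of level $q$. The conductor is the square of the size of this family, and no power saving is known in the second moment. We use a mollifier with a barrier, together with a large sieve inequality for twisted quadratic characters.
\end{abstract}

\maketitle

\section{Introduction}

The usual way to show that many $L$-functions in a family are non-zero at the central point is to compare two mollified moments. This asks for a power saving in the second moment, which becomes harder to obtain as the ratio of $\log$(conductor) to $\log$(family size) grows. For symmetric square $L$-functions, unconditional positive proportions have been confined to ratios below $2$. In this paper we treat a family with ratio $2$.

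Fix an even $k\ge2$. For a prime $q$ let $H_k^*(q)$ be the set of newforms of weight $k$, level $q$ and trivial character. It has $\asymp q$ elements. If $f\in H_k^*(q)$ has normalized Hecke eigenvalues $\lambda_f(n)$, then
\[
L(s,\sym f)=\zeta^{(q)}(2s)\sum_{n\ge1}\frac{\lambda_f(n^2)}{n^s},\qquad \Re s>1,
\]
where a superscript indicates omitted Euler factors. This function is entire, and $q^sL_\infty(s)L(s,\sym f)$ is invariant under $s\mapsto1-s$, where
\[
L_\infty(s)=\pi^{-3s/2}\Gamma(\tfrac{s+1}2)\Gamma(\tfrac{s+k-1}2)\Gamma(\tfrac{s+k}2).
\]
Thus the conductor is $q^2$.

Khan \cite{khan} proved that $L(\hf,\sym f)\ne0$ for a harmonic proportion $\frac{19}{27}-o(1)$ of the forms of level one, on average over the weight. Balkanova and Frolenkov \cite{bf2} raised this to $76.69\%$, and also treated Maass forms in windows whose length is a power of the spectral parameter \cite{bf3}. Blomer \cite{blomer} obtained a positive proportion for prime level and quadratic nebentypus, where the conductor drops to $q$. Khan singled out ratio $2$ as the real difficulty, in the case of one large weight. For one large level, Iwaniec and Michel \cite{im} bounded the mean square of the central values by $q^\epsilon$, which leads to a proportion $q^{-\epsilon}$. A positive proportion follows from the density theorem of Iwaniec, Luo and Sarnak \cite{ils} if the Generalized Riemann Hypothesis is assumed. We remove this assumption.

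\begin{theorem}\label{main}
Let $k\ge2$ be even. There is a constant $c>0$ such that, for every sufficiently large prime $q$,
\[
\#\big\{f\in H_k^*(q):\ L(\hf,\sym f)\ge\sqrt{\log q}\,\big\}\ge c\,\#H_k^*(q).
\]
The same holds with harmonic weights.
\end{theorem}

The constant $c$ is small and we have not computed it. We do not settle the problem for one large weight at level one. There even the Lindel\"of bound on average is unknown; see \cite{ky}.

\subsection{Symmetry type}

Put $\ell=\log q$ and $\Lambda=\log\log q$. The family is symplectic, so the conjectures of Keating and Snaith \cite{ks} predict that $\log L(\hf,\sym f)$ is Gaussian with mean $\Lambda/2$ and variance $\Lambda$. The number $\sqrt\ell$ in Theorem \ref{main} is therefore the expected median.

The positive mean is essential to the proof. The central value is a sum over $n$ up to about $q$. Let $L_H$ be the part with $\log(q/n)\asymp H$. Its root mean square should be $H^{3/2}$, but its typical size should be only $H^{1/2}$. So the longest parts of the sum, which are the hardest to mollify, should also be the smallest.

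\subsection{The mollifier method}

We can compute the first moment with a mollifier $M$ of length $q^\delta$. In the second moment of $L_H$ we can only afford the factors of $M$ of total length $e^{\delta_1H}$. We build a barrier into $M$ so that the other factors are nearly bounded, and remove them by H\"older's inequality. This bounds the moment of order $4/3$ of $L(\hf,\sym f)M(f)$, which suffices. Mollifiers made from blocks of primes, and barriers, come from the work of Radziwi\l\l\ and Soundararajan \cite{rs} and Harper \cite{harper}.

The off-diagonal part of the mollified second moment is a mean value of products of Dirichlet $L$-functions. Their characters are quadratic characters twisted by arbitrary characters of small conductor. We obtain no power saving here. Instead we find that the mollifier reduces the off-diagonal by about $H^{-6}$, while it reduces the diagonal by $H^{-2}$.

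To use this gain we need a twisted form of Heath-Brown's quadratic large sieve \cite{hb2} that loses only a power of $\ell$. His recursion must then be run many times without losing even a constant at each step. We achieve this by enlarging the set of square-free integers at every prime, using the vertex operators of $U_\qq(\widehat{\mathfrak{sl}}_2)$. A link between quantum affine algebras and the local factors of multiple Dirichlet series was found by Brubaker, Buciumas and Bump \cite{bbb}. A recursion with bounded total loss, for the coefficients of a cusp form, was used by Li \cite{li}.

\subsection{Notation}

Implied constants may depend on $k$. We write $n\sim N$ for $N\le n<2N$, and $\br t=2+|t|$. A sum $\sumb$ is over odd square-free integers.

Products of Dirichlet characters are taken to be primitive. A character $\psi=\prod_p\psi_p$ has conductor $\ff_\psi$, and $\psi^\circ$ is the character of $\mathbb Q_{>0}$ with $\psi^\circ(p)=\prod_{p'\ne p}\psi_{p'}(p)$. For odd $n$, the primitive character inducing $(\frac{\cdot}{n})$ is $\chi_n$. Also $\chi_4=(\frac{-4}{\cdot})$ and $\chi_8=(\frac{8}{\cdot})$.

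Let $\vartheta_p$ be independent Sato--Tate angles, and let $U_n$ be multiplicative with $U_{p^j}=\sin((2j+1)\vartheta_p)/\sin\vartheta_p$. The $U_n$ are orthonormal for the expectation $\E$, and
\begin{equation}\label{hecke}
U_{p^i}U_{p^j}=\sum_{|i-j|\le l\le i+j}U_{p^l}.
\end{equation}
A \emph{polynomial} is a finite sum $Q=\sum x_rU_r$ over $(r,2q)=1$. Its \emph{length} is the largest $r$ that occurs, and $Q(f)=\sum x_r\lambda_f(r^2)$.

\section{The first twisted moment}

Let $\sumh$ denote the sum over $H_k^*(q)$ with the weights
\[
\frac{\Gamma(k-1)}{(4\pi)^{k-1}\br{f,f}}\asymp\frac1{qL(1,\sym f)}.
\]
Put $g(u)=2u\,\zeta^{(q)}(1+2u)e^{u^2}L_\infty(\hf+u)/L_\infty(\hf)$. This is holomorphic for $\Re u>-1$, and $g(0)=1-1/q$.

\begin{theorem}\label{first}
For $r<q$,
\[
\sumh L(\hf,\sym f)\lambda_f(r^2)=\frac1{2\pi i}\int_{(2)}\frac{g(u)q^u}{r^{1/2+u}}\frac{du}{u^2}+O(r^2q^{-1/7}).
\]
\end{theorem}

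\subsection{Petersson trace formula}

If we add an orthonormal basis of oldforms to $\sumh\lambda_f(m^2)\lambda_f(n^2)$, we obtain
\begin{equation}\label{pet}
\delta_{m,n}+\sum_{q\mid c}\frac{S(m^2,n^2;c)}c\,\phi\Big(\frac{4\pi mn}c\Big),\qquad\phi=2\pi i^kJ_{k-1}.
\end{equation}
For $q\nmid n$ the oldforms contribute $O(q^{-1}(m,q)^{1/2}(mn)^\epsilon)$; see \cite[\S2]{ils}.

\subsection{Approximate functional equation}

For $\Omega$ holomorphic in $\Re u>0$, real on the real axis and bounded on vertical lines, put
\[
L_\Omega(f)=\sum_n\frac{\lambda_f(n^2)}{\sqrt n}\cdot\frac1{2\pi i}\int_{(2)}g(u)\Omega(u)\Big(\frac qn\Big)^udu .
\]
Inside an expectation we replace $\lambda_f(n^2)$ by $U_n$. The functional equation gives $L(\hf,\sym f)=L_\Omega(f)$ for $\Omega=u^{-2}$.

\subsection{Kloosterman sums}

Let $\rho_d(D)=\#\{x\bmod2d:x^2\equiv D\bmod4d\}$ and $\nu_c=\sum_{d\mid c}\mu(c/d)\rho_d$. The following identity is well known (see \cite{bf1}):
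\begin{equation}\label{kl}
\frac1c\sum_{m\bmod c}S(m^2,n^2;c)e(mt/c)=\nu_c(t^2-4n^2).
\end{equation}
The right side is multiplicative in $c$. We have $\nu_{p^l}(D)\ll p^{l/2}$, and $\nu_{p^l}(D)=0$ unless $p^{l-1}\mid D$. If $p$ is odd, $l\ge1$ and $D=p^{l-1}D'$, then
\begin{equation}\label{nu}
\nu_{p^l}(D)=\begin{cases}p^{(l-1)/2}\chi_p(D')&l\text{ odd},\\ p^{l/2}\,(1_{p\mid D'}-1/p)&l\text{ even}.\end{cases}
\end{equation}

\subsection{Proof of Theorem \ref{first}}

We may restrict the series for $L(\hf,\sym f)$ to $m\le q^{1+\epsilon}$. The diagonal in \eqref{pet} gives the main term, and the oldforms give $O(q^{-1/2+\epsilon})$. Write $c=qc'$. By Weil's bound and $\phi(x)\ll x$, the terms with $c'>q^{1/3}$ give $O(r^2q^{-1/6+\epsilon})$.

For $c'\le q^{1/3}$ we have $\nu_c\ll c'$. By \eqref{kl} and completion, the partial sums of $S(m^2,r^2;c)$ over $m$ are $O(q^\epsilon cc')$. The weight attached to $m$ has supremum and total variation $O(rq^{1/2+\epsilon}c^{-2})$. Hence these terms give $O(rq^{-1/6+\epsilon})$. \qed

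\section{A large sieve for twisted quadratic characters}

In this section $\ell$ is an arbitrary large parameter. Let $\cX(F,\ell)$ be the set of primitive $\psi$ with $\ff_\psi\le F$ such that $p>\ell^8$ and $\psi_p^2\ne1$ for every $p\mid\ff_\psi$.

\begin{theorem}\label{sieve}
There is an absolute constant $B_0$ such that, if $\ell\ge B_0$, $F\ge1$ and $(F\ell)^{B_0}\le Y\le A\le e^\ell$, then
\[
\sum_{\psi\in\cX(F,\ell)}\ \sumb_{\substack{c\le A/Y\\(c,\ff_\psi)=1}}\Big|\sumb_{a\sim A}\alpha_a\psi(a)\Big(\frac ac\Big)\Big|^2\ll\ell^{B_0}F^{1/10}A\sum|\alpha_a|^2 .
\]
If $\log Y\ge\sqrt\ell\log\ell$, the factor $\ell^{B_0}F^{1/10}$ may be replaced by $\ell/\log Y$.
\end{theorem}

\subsection{A local construction}

Put $Z_p(x)=\prod_{j\ge0}(1-p^{-2j-1}x^2)/(1-p^{-2j}x^2)$.

\begin{lemma}\label{local}
For each prime $p$ there are a set $\mathcal H_p$, a degree $v:\mathcal H_p\to\mathbb Z_{\ge0}$ with finite fibres, a charge $\kappa:\mathcal H_p\to\mathbb Z$ with $\kappa\equiv v\bmod2$, and a real symmetric matrix $B_p$ on $\mathcal H_p$ with these properties.

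\textup{(i)} There are unique elements $\mathsf0,\mathsf1,\mathsf2$ of degrees $0,1,2$. We have $\kappa(\mathsf0)=0$ and
\begin{gather*}
B_p(\mathsf0,\mathsf0)=B_p(\mathsf1,\mathsf0)=1,\qquad B_p(\mathsf1,\mathsf1)=0,\\
B_p(\mathsf2,\mathsf0)=(p+1)^{-1/2},\qquad B_p(\mathsf2,\mathsf1)=-p(p+1)^{-1/2}.
\end{gather*}

\textup{(ii)} $B_p(a,c)=0$ unless $\kappa(a)+\kappa(c)\in\{0,1\}$.

\textup{(iii)} Let $\nu=v(c_1)+v(c_2)$. For $|x|<1$,
\[
\sum_aB_p(a,c_1)B_p(a,c_2)x^{v(a)}=\frac{P(x)}{Z_p(x)}\times\begin{cases}(1-x)^{-1}&\nu\text{ even},\\1&\nu\text{ odd},\end{cases}
\]
where $P$ is a polynomial in $x$ with $P(x)=(px^2)^{\lfloor\nu/2\rfloor}P(1/(px))$. If $\nu$ is even, then $P(1/p)=\delta_{c_1,c_2}$.
\end{lemma}

\begin{proof}
Let $\qq=-p^{-1/2}$. Let $V_0,V_1$ be the irreducible level one highest weight modules of $U_\qq(\widehat{\mathfrak{sl}}_2)$, whose generators are $e_i,f_i,t_i$ $(i=0,1)$. Denote the highest weight vectors by $|i\rangle$ and the principal grading by $D$. We use the following standard facts \cite[Chapters 5, 6 and Appendix]{jm}, \cite[\S6]{dfjmn}.

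There are unique operators $\Phi_\pm$ from $V_i$ to the completion of $V_{1-i}$ such that $\langle1|\Phi_-|0\rangle=\langle0|\Phi_+|1\rangle=1$,
\begin{equation}\label{inter}
\begin{gathered}
\Phi_\pm t_1=\qq^{\pm1}t_1\Phi_\pm,\qquad[\Phi_-,e_1]=0,\qquad[\Phi_+,e_1]=t_1\Phi_-,\\
\Phi_+f_1=\qq^{-1}f_1\Phi_+,\qquad\Phi_-f_1=\qq f_1\Phi_-+\Phi_+,
\end{gathered}
\end{equation}
and the same relations hold for the index $0$ with $\Phi_+,\Phi_-$ interchanged. Put $\Phi_\pm(\zeta)=\zeta^D\Phi_\pm\zeta^{-D}$, $\zeta=\zeta_2/\zeta_1$ and $W(\zeta)=(\qq^2\zeta^2;\qq^4)_\infty/(\qq^4\zeta^2;\qq^4)_\infty$. Let
\[
S_\pm(\zeta_1,\zeta_2)=\Phi_+(\zeta_1)\Phi_\pm(\zeta_2)+\Phi_-(\zeta_1)\Phi_\mp(\zeta_2).
\]
The matrix elements of each product here are Laurent polynomials times $W(\zeta)/(1-\qq^2\zeta^2)$. For highest weight vectors this is the known two-point function, and \eqref{inter} reduces the general case to that one. The commutation relation, for meromorphically continued matrix elements, and the inversion relation give
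\begin{equation}\label{comm}
\begin{aligned}
S_+(\zeta_2,\zeta_1)&=\zeta\frac{W(1/\zeta)}{W(\zeta)}S_+(\zeta_1,\zeta_2),\\
S_-(\zeta_2,\zeta_1)&=\zeta\frac{W(1/\zeta)}{W(\zeta)}\frac{1+\qq\zeta}{\zeta+\qq}S_-(\zeta_1,\zeta_2),\\
S_-(-\qq^{-1},1)&=W(1)^{-1}\,\mathrm{id}.
\end{aligned}
\end{equation}

For the positive parameter $-\qq$, the modules have a positive definite form with $t_i^T=t_i$ and $f_i^T=t_i^{-1}e_i$ \cite[Theorem 4.4]{zg}. Let $\varsigma_i=-1$ on $V_i$ and $\varsigma_i=1$ on $V_{1-i}$. Replacing $(e_i,t_i)$ by $(-\varsigma_ie_i,\varsigma_it_i)$ changes the parameter to $\qq$. So our modules have a positive definite form with $f_i^T=-t_i^{-1}e_i$. Transposing \eqref{inter} gives the same relations with $\Phi_\pm$ replaced by $\Phi_\mp^T$. By uniqueness, $\Phi_\pm^T=\Phi_\mp$.

Identify $V_1$ with $V_0$ by the diagram automorphism. Let $\mathcal H_p$ be an orthonormal basis of real weight vectors. To a vector whose weight is $n_0\alpha_0+n_1\alpha_1$ below the highest, give $v=n_0+n_1$ and $\kappa=n_0-n_1$. Put
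\[
B_p(a,c)=p^{(v(a)+v(c))/4}\br{a,(\Phi_++\Phi_-)c}.
\]
This is symmetric, and the first relation in \eqref{inter} gives (ii). The others give (i), with $\mathsf1=p^{-1/4}f_0|0\rangle$ and $\mathsf2=(p^2+p)^{-1/2}f_1f_0|0\rangle$.

Let $x=-\qq\zeta$, so that $W(\zeta)=1/Z_p(x)$. The sum in (iii) equals
\[
p^{\nu/4}\zeta_1^{-v(c_1)}\zeta_2^{v(c_2)}\br{c_1,S_\pm(\zeta_1,\zeta_2)c_2},
\]
with the sign $+$ for odd $\nu$ and $-$ for even $\nu$. Thus $P$ is rational, with finite poles at most at $x=\pm1$. The first two relations in \eqref{comm} give its functional equation, which rules out these poles. The third gives $P(1/p)$.
\end{proof}

A \emph{state} is a sequence $\ba=(a_p)$, with $a_p\in\mathcal H_p$ for odd $p$, almost all equal to $\mathsf0$. Its size is $a=\prod p^{v(a_p)}$, written with the same letter in italics. Every odd cube-free integer is the size of exactly one state. Put $B(\ba,\bc)=\prod B_p(a_p,c_p)$ and
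\[
Z(s,\psi)=\prod_{j\ge0}\frac{L(s+2j,\psi)}{L(s+2j+1,\psi)},\qquad Z(s)=Z(s,1).
\]

\subsection{Dyadic intervals}

For square-free integers, the dyadic form of Heath-Brown's inequality is also the subject of \cite{jlt}. We need a version for states.

\begin{lemma}\label{dyadic}
For $A,N\ge1$,
\[
\sum_{a\sim A}\Big|\sum_{n\sim N}\alpha(\bn)\chi_n^\circ(a)B(\ba,\bn)\Big|^2\ll(A+N)\sum|\alpha(\bn)|^2,
\]
where the sums are over states.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is supported on one class modulo $8$ and on $|\log(n/N)|\le\epsilon$. For two such states let $m=n_1n_2$ and $K(\ba)=\chi_m^\circ(a)B(\ba,\bn_1)B(\ba,\bn_2)$. By Lemma \ref{local},
\[
\Xi(s)=\Big(\frac m\pi\Big)^{s/2}\Gamma\Big(\frac s2\Big)\frac{Z^{(2)}(2s)}{1-2^{-s}}\sum_\ba\frac{K(\ba)}{a^s}
\]
equals $(m/\pi)^{s/2}\Gamma(s/2)L(s,\chi_m)\prod_pP(\chi_m^\circ(p)p^{-s})$. So $\Xi(s)=\Xi(1-s)$, and its residue at $1$ is $n_1\delta_{\bn_1,\bn_2}$.

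Let $\xi_0$ be Riemann's entire function. The function
\[
G(s)=\xi_0(2s+1)\xi_0(3-2s)\Gamma(\tfrac{s+1}2)\Gamma(1-\tfrac s2)\Gamma(s+1)\Gamma(2-s)
\]
is also symmetric. For $R\ge1$, the integral of $(s-\hf)\Xi(s)G(s)(R^s+R^{1-s})$ over $\Re s=\hf$ therefore vanishes. Moving to $\Re s=\frac32$ gives
\begin{equation}\label{orth}
\sum_\ba K(\ba)W_R\Big(\frac a{\sqrt m}\Big)=\hf G(1)(R+1)n_1\delta_{\bn_1,\bn_2},
\end{equation}
where $W_R(y)=W(y/R)+RW(Ry)$ and $W$ has the Mellin transform
\[
\frac{2\xi_0(2s)\xi_0(3-2s)}{(2\sqrt\pi)^{s}}\,\Gamma(s+\tfrac32)\Gamma(1-\tfrac s2)\cdot\frac{Z(2s+2)}{(1-2^{-s})Z_2(2^{-s})}\cdot\Gamma(s+1)\Gamma(2-s).
\]
For $0<\Re s<2$, each factor is the Mellin transform of a positive measure. For $\xi_0$ this is Riemann's formula. For $Z$ use $\zeta(s)/\zeta(s+1)=\sum\varphi(n)n^{-s-1}$, and for the factor at $2$ use Lemma \ref{local}(iii). The last pair of gamma factors is the transform of $2y/(1+y)^3$. Hence $W>0$, and $|W(ye^z)|\ll W(y)$ for complex $|z|\le1$.

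Let $\Delta<\infty$ be the norm of the form $\sum_\ba W_R(a/N)|\sum_\bn\cdots|^2$ on our $\alpha$. Expand the weight in \eqref{orth} in powers of $\log(N/\sqrt{n_1n_2})$. Cauchy's inequality gives $\Delta\le O(RN)+O(\epsilon\Delta)$, so $\Delta\ll RN$ for small fixed $\epsilon$. Now take $R=\max(A/N,N/A)$.
\end{proof}

Let $\varrho_e(n)=\prod_{p\mid(e,n)}(-p)$, and let $\sigma_1$ be the sum of divisors. Taking $a=ce^2$ and using reciprocity, we obtain an inequality with pseudo-characters of Selberg's type:
\begin{equation}\label{pseudo}
\sumb_{\substack{ce^2\sim A\\(c,e)=1}}\frac1{\sigma_1(e)}\Big|\sumb_{n\sim N}\alpha_n\varrho_e(n)\Big(\frac nc\Big)\Big|^2\ll(A+N)\sum|\alpha_n|^2 .
\end{equation}

\subsection{An exchange formula}

Let $\cX\subset\cX(F,\ell)$ be stable under $\psi\mapsto\psi\chi_p$ for $p\mid\ff_\psi$. A \emph{mode} is a pair $\mu=(\psi,\xi)$ with $\psi\in\cX$ and $\xi$ a character of conductor dividing $8$. There are $O(F^2)$ modes. Put
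\[
T_p^\psi(a,c)=\begin{cases}p^{-v(a)/2}B_p(a,c)&p\nmid\ff_\psi,\\ \delta_{a,c}&p\mid\ff_\psi,\end{cases}
\]
and
\[
X_\mu(\ba,\bc)=(\psi\xi)^\circ(a/c)\,\chi_c^\circ(a)\prod_pT_p^\psi(a_p,c_p).
\]
On fixing the components at $p\mid\ff_\psi$, Lemma \ref{dyadic} shows that
\begin{equation}\label{block}
\text{the block $a\sim A$, $c\sim C$ of $X_\mu$ has norm}\ \ll(1+C/A)^{1/2}.
\end{equation}
Smooth weights in $\log(a/c)$ can be inserted by Fourier inversion.

For two modes write $\ff_i=\ff_{\psi_i}$, $\psi=\psi_1\bar\psi_2$, $\xi=\xi_1\xi_2$, $S=2\ff_1\ff_2$, and let $\ff^*$ be the conductor of $\psi^2$. Let $\mathcal P$ be either the set of all pairs of modes or the set of pairs with $\psi^2\ne1$. Suppose that $\ff^*\ge F_1$ on $\mathcal P$. For $\Re w<0$ put
\[
\cG(w)=\sum_\ba X_{\mu_1}(\ba,\bc_1)\overline{X_{\mu_2}(\ba,\bc_2)}\,a^w .
\]
To cancel the poles of its continuation we take $D=(F\ell)^{20}$ and use the entire function
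\[
N(w)=L^{(S)}(2-2w,\psi^2)(1-D^{w-1/2})(1-D^{w-1})\sum_{d\le D,\,(d,S)=1}\frac{\mu(d)\psi^2(d)}{d^{2-2w}}.
\]
Then $N(w)=1+O(D^{-1/4})$ for $\Re w\le\frac15$, and $N(w)\ll D^{O(1)}\br w$ for $\Re w\le\frac65$.

\begin{lemma}\label{exchange}
The function $N\cG$ is holomorphic, of polynomial growth, for $-1\le\Re w\le\frac65$. The only exception is a simple pole at $0$, with residue $O(1)$, when $\mu_1=\mu_2$ and $\bc_1=\bc_2$.

There are unimodular functions $g_\mu(\bc)$, $g^*_\mu(\bc)$ and matrices $\cR_\bh(w)$, indexed by pairs of modes, such that on $\Re w=\frac65$
\begin{multline*}
1_{\mathcal P}(\mu_1,\mu_2)N(w)\cG(w)=\sum_{\bh,\mu_1',\mu_2'}\cR_\bh(w)[(\mu_1,\mu_2'),(\mu_2,\mu_1')]\\
\times g_{\mu_1}(\bc_1)\overline{X_{\mu_2'}(\bc_1,\bh)}\ g^*_{\mu_2}(\bc_2)X_{\mu_1'}(\bc_2,\bh)\Big(\frac{c_1c_2}h\Big)^w .
\end{multline*}
These matrices are holomorphic, of norm $\ll D^{O(1)}\br w^2$, for $0\le\Re w\le\frac65$. Their norm is at most $1+O(1/\ell)$ on $\Re w=0$, and is $O(F_1^{-1/50})$ on $\Re w=\frac1{10}$ and on $\Re w=\frac15$.
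\end{lemma}

\begin{proof}
\emph{Euler products.} Let $m=c_1c_2$, $\nu_p=\mathrm{ord}_p\,m$, $\omega=\psi\chi_m\xi$ and $z_p=\omega^\circ(p)p^w$. By Lemma \ref{local}, $\cG$ is a Dirichlet polynomial times $L^{(S)}(1-w,\omega)/Z^{(S)}(2-2w,\psi^2)$. It vanishes unless $\bc_1,\bc_2$ agree at the primes dividing $(\ff_1,\ff_2)$, which we now assume. Then $\omega=1$ only if $\mu_1=\mu_2$ and $m$ is a square. The first assertion follows from the value of $P(1/p)$.

Let $X'_\mu(\bc,\bh)$ be $X_\mu(\bc,\bh)$ with $\chi_h^\circ(c)$ replaced by $\chi_c^\circ(h)$. The series
\[
\cG'(w)=\sum_\bh\overline{X'_{\mu_2}(\bc_1,\bh)}X'_{\mu_1}(\bc_2,\bh)(m/h)^w
\]
converges absolutely for $\Re w>1$. Let $\cG_p$ and $\cG'_p$ be the local sums over $a_p$ and $h_p$, with the weights $z_p^{v(a_p)}$ and $z_p^{-v(h_p)}$. Then
\[
\cG/\cG'=\chi_m^\circ(m)\prod_{p>2}z_p^{-\nu_p}\cG_p/\cG_p',
\]
the two products being continued separately. For $p\mid\ff_1\ff_2$ each local sum has one term, and $\cG_p=z_p^{\nu_p}\cG'_p$. For other $p$, Lemma \ref{local}(iii) gives
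\[
z_p^{-\nu_p}\frac{\cG_p}{\cG_p'}=\frac{Z_p(1/z_p)}{Z_p(z_p/p)}\times\begin{cases}(1-1/z_p)/(1-z_p/p)&\nu_p\text{ even},\\ \sqrt p/z_p&\nu_p\text{ odd}.\end{cases}
\]
Let $p^{n_p}$ be the conductor of $\omega_p$. We apply
\[
\frac{L(1-w,\omega)}{L(w,\bar\omega)}=\frac{\Gamma(w)}{(2\pi)^w}\big(e^{-\pi iw/2}+\omega(-1)e^{\pi iw/2}\big)\prod_p\tau(\omega_p)(z_p/p)^{n_p}
\]
and Gauss's formula $\chi_m^\circ(m)\prod_{\nu_p\text{ odd}}\varepsilon_p=\varepsilon_m$, where $\varepsilon_n=1,i$ for $n\equiv1,3\bmod4$. The result is
\begin{equation}\label{ratio}
N\cG=\rho(w)K_\xi(m)\prod_{p\mid\ff_1\ff_2}R_p\cdot\cG',
\end{equation}
where
\[
\rho(w)=\frac{\Gamma(w)}{(2\pi)^w}\frac{L(2w,\bar\psi^2)}{L(2w+1,\bar\psi^2)}\frac{Z^{(S)}(2+2w,\bar\psi^2)}{Z^{(S)}(2-2w,\psi^2)}N(w)
\]
is holomorphic for $0\le\Re w\le\frac65$, and
\[
R_p=\begin{cases}
\theta_p^{[\nu_p\text{ odd}]}\,\tau(\psi_p)(z_p/p)^{n_p}&\psi_p^2\ne1,\\
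\varepsilon_pp^{-1/2}(z_p-z_p^{-1})/(1-z_p^{-2}/p)&\psi_p=\chi_p,\\
(1-p^{-1}+z_p^{-1}-z_p/p)/(1-z_p^{-2}/p)&\psi_p=1.
\end{cases}
\]
Here $\theta_p=\tau(\psi_p\chi_p)/(\varepsilon_p\tau(\psi_p))$ is unimodular. The last two cases occur only for $p\mid(\ff_1,\ff_2)$.

The factor $K_\xi(m)$ collects $\varepsilon_m$ and the places $2$ and $\infty$. Put $y=\psi(2)2^w$ and
\[
A_\pm=\hf\big((1\pm i)e^{-\pi iw/2}+(1\mp i)\psi(-1)e^{\pi iw/2}\big).
\]
As a function of $m$, the product $(1-y^{-2}/2)K_\xi$ is
\begin{equation}\label{table}
\begin{array}{ll}
(A_++A_-\chi_4)\big(\hf+(y^{-1}-y/2)\chi_8\big)&\text{if }\xi=1,\\[2pt]
\hf(y^2-1)(A_+\chi_4-A_-)&\text{if }\xi=\chi_4,\\[2pt]
8^{-1/2}(y^3-y)(A_++A_-\chi_4)\chi_8&\text{if }\xi=\chi_8,\\[2pt]
8^{-1/2}(y^3-y)(A_+\chi_4-A_-)\chi_8&\text{if }\xi=\chi_4\chi_8.
\end{array}
\end{equation}

\emph{Separating the variables.} Write $K_\xi=\sum_{\eta\bmod8}r(\xi,\eta)\eta$. Split each $R_p$ into its even and odd parts in $z_p$, and let $d$ be the product of the primes at which the odd part is taken. Since $z_p=\xi(p)\chi_m^\circ(p)\psi^\circ(p)p^w$, the multiplier in \eqref{ratio} becomes
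\[
\sum_{d,\eta}\rho_d(w)\,\xi(d)r(\xi,\eta)\cdot\eta(m)\,\chi_m^\circ(d)\prod_p\theta_p^{[\nu_p\text{ odd}]},
\]
where $\rho_d$ depends only on $\psi_1,\psi_2,d$. The last product is over primes dividing exactly one of $\ff_1,\ff_2$. We absorb the three factors that involve $m$ using the reciprocity law
\[
\chi_c^\circ(h)=\chi_h^\circ(c)\,(-1)^{\frac{c-1}2\frac{h-1}2}\prod_p\chi_4(p)^{\mathrm{ord}_pc\,\cdot\,\mathrm{ord}_ph}
\]
and the fact that $\bc_1$ agrees with $\bh$ at the primes dividing $\ff_2$, and $\bc_2$ at those dividing $\ff_1$.

The factor $\eta(m)$ changes $\xi_i$ into $\xi_i\eta$. Next, the square-free part $e_2$ of $d\ff_1$ divides $\ff_2$, and $\chi_{c_1}^\circ(d)=\chi_{c_1}^\circ(\ff_1)\chi_{c_1}^\circ(e_2)$. The first factor goes into $g_{\mu_1}$. The second changes $\psi_2$ into $\psi_2\chi_{e_2}$ and multiplies $\xi_2$ by $\chi_4^{(e_2-1)/2}$, up to a sign depending on $\bh$ and $e_2$. The factor $\chi_{c_2}^\circ(d)$ is treated symmetrically.

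If $p\mid\ff_1$ and $p\nmid\ff_2$, then $\theta_p$ depends only on $\psi_1$. By Lemma \ref{local}(ii), its exponent is $\kappa(c_{1,p})+\kappa(h_p)$. Define $\theta_p$ from $\psi_1$ in the same way for every $p\mid\ff_1$, and put $\prod_{p\mid\ff_1}\theta_p^{\kappa(c_{1,p})}$ into $g_{\mu_1}$. What is left is a unimodular function of $\bh,\psi_1,\psi_2$. The primes dividing $\ff_2$ are treated symmetrically.

Finally, if $\kappa+\kappa'\in\{0,1\}$ then $\kappa\kappa'\equiv\binom\kappa2+\binom{\kappa'}2\bmod2$. So reciprocity changes $X'$ into $X$ at the cost of a sign depending only on $\bc$, a sign depending on $\bh$ and the mode, and a permutation of the modes for each $\bh$. This proves the formula.

\emph{The norm.} Fix $\psi_1,\psi_2,d,\bh$. Up to phases and relabelling, the corresponding block of $\cR_\bh$ has the entry $\rho_d\,\xi(d)r(\xi,\eta)$ in row $(\xi_1,\xi_2\eta)$ and column $(\xi_2,\xi_1\eta)$. It splits according to $\lambda=\xi\eta$ into four convolution matrices. Their eigenvalues are $\rho_d\sum_\xi\xi(n)r(\xi,\xi\lambda)$ for $n\in(\mathbb Z/8)^\times$. By \eqref{table}, each is $\pm\rho_dA_\pm/(1-y^{-2}/2)$ times one of
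\[
1-\frac{y^2}2,\qquad y^2\Big(\frac12\pm\frac{y-y^{-1}}{\sqrt2}\Big),\qquad y^{-1}-\frac y2 .
\]
For $|y|=1$ all of these have modulus $|1-y^{-2}/2|$. So for $w=it$ the block has norm $|\rho_d|\sqrt{\cosh\pi t}$.

Now let $0\le\Re w\le\frac15$. Fix $\psi_1$ and $\psi_2\chi_{e_2}$, and sum $|\rho_d|$ over the possible $(\psi_2,d)$. A prime with $\psi_p^2\ne1$ allows one choice, of modulus $p^{n_p(\Re w-1/2)}$. Any other prime allows one choice with $\psi_p=1$, of modulus at most $1+O(p^{-1/4})$, and at most one with $\psi_p=\chi_p$, of modulus $O(p^{-1/4})$. The same holds for columns. Since $\sum_{p\mid\ff_1}p^{-1/4}\le1/\ell$, Schur's test bounds $\|\cR_\bh\|$ by the maximum over $\mathcal P$ of
\[
(1+O(1/\ell))\,(\ff^*)^{\Re w-1/2}|\rho(w)|\times\begin{cases}\sqrt{\cosh\pi t}&w=it,\\O(e^{\pi|t|/2})&t=\Im w\text{ in general}.\end{cases}
\]
For $w=it$ the two values of $Z^{(S)}$ are conjugate. As $\psi^2$ is even,
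\[
|\Gamma(it)|^2\cosh(\pi t)\,\big|L(2it,\bar\psi^2)/L(1+2it,\bar\psi^2)\big|^2=\ff^* .
\]
So the norm is at most $1+O(1/\ell)$.

For $\Re w=\sigma\in\{\frac1{10},\frac15\}$, the functional equation bounds the norm by
\[
O\big((\ff^*\br t)^{-\sigma}|L(1-2w,\psi^2)|\big)\ll(\ff^*\br t)^{-\sigma/4+\epsilon}\ll F_1^{-1/50}.
\]
Here we used convexity and Heath-Brown's bound $L(\hf+it,\chi)\ll(\ff_\chi\br t)^{3/16+\epsilon}$ \cite{hb1}. The bound in the whole strip follows from convexity and the usual lower bounds for $L$-functions on $\Re s\ge1$.
\end{proof}

\subsection{The recursion}

Consider arrays $b=(b_\mu(\bc,x))$ of smooth functions of $x\in\mathbb R$, and put $\hat b(s)=\int b(x)e^{-sx}dx$. Define
\begin{gather*}
(X_\mu b_\mu)(\ba)=\sum_\bc X_\mu(\ba,\bc)\,b_\mu\Big(\bc,\log\frac ac\Big),\qquad Xb=\sum_\mu X_\mu b_\mu,\\
\|b\|_\sigma^2=\sum_{\mu,\bc}\int|\hat b_\mu(\bc,\sigma+it)|^2(1+t^2)^{10}dt,\qquad[b]_E^2=\|b\|_0^2+e^{E/5}\|b\|_{1/10}^2 .
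\end{gather*}
Let $\Delta(C,E)$ be the best constant in $\|Xb\|^2\le\Delta[b]_E^2$ for $b$ supported on $c\le C$ and $0\le x\le2\ell$. It is finite, and is zero if $C<1$. Indeed, splitting the range of $x$ into unit intervals, \eqref{block} gives
\begin{equation}\label{single}
\|X_\mu b_\mu\|^2\ll\ell\|b_\mu\|_0^2 .
\end{equation}

\begin{lemma}\label{step}
Let $C\le e^\ell$, $\frac12B_0\log(F\ell)\le E\le\ell$ and $0\le E'\le10\log\ell$. Put $\Delta'=\Delta(Ce^{-E/100},E-E')$. If $b$ is supported as above and $[b]_E=1$, then
\[
\Big|\sum_{\mathcal P}\br{X_{\mu_1}b_{\mu_1},X_{\mu_2}b_{\mu_2}}\Big|\le O(1)+\big(1+O(\ell^{-1}+F_1^{-1/50}e^{-E'/10})\big)\Delta' .
\]
\end{lemma}

\begin{proof}
The support conditions give $\|b\|_{-1/\ell}\ll1$ and $\|b\|_{3/5}\ll e^{-E/10}$. If $B_0$ is large, $e^{-E/20}$ outweighs every factor $D^{O(1)}$ below. The sum to be estimated is
\[
\sum_{\mathcal P}\sum_{\bc_1,\bc_2}\frac1{(2\pi i)^2}\iint\hat b_{\mu_1}(\bc_1,s_1)\overline{\hat b_{\mu_2}(\bc_2,\bar s_2)}\,c_1^{-s_1}c_2^{-s_2}\cG(s_1+s_2)\,ds_1ds_2,
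\]
on the lines $\Re s_i=-1/\ell$.

We first replace $\cG$ by $N\cG$. In the difference, split $X_{\mu_i}(\ba,\bc_i)$ smoothly into the parts $a\gg c_i$ and $a\ll c_i$. For the second part move $s_i$ to $\Re s_i=\frac35$. By \eqref{block}, both parts of the matrix $X_{\mu_i}(\ba,\bc_i)(a/c_i)^{s_i}$ then have norm $O(\ell)$. So the difference is
\[
\ll F^2\ell^2\big(D^{-1/4}+D^{O(1)}e^{-E/10}\big)\ll1.
\]

Next move both lines to $\frac35$. The pole contributes $O(\|b\|_0^2)$. For $\alpha$ supported on $c\le C$ put
\[
\Theta_\alpha(\mu,\bh,s)=\sum_\bc\alpha(\bc)\overline{X_\mu(\bc,\bh)}(c/h)^s .
\]
Let $\alpha_\mu(s)=g_\mu\hat b_\mu(\cdot,s)$ and $\alpha^*_\mu(s)=\overline{g^*_\mu}\,\hat b_\mu(\cdot,s)$. By Lemma \ref{exchange}, the integrand is now
\begin{equation}\label{form}
\sum\cR_\bh(s_1+s_2)[(\mu_1,\mu_2'),(\mu_2,\mu_1')]\,\Theta_{\alpha_{\mu_1}(s_1)}(\mu_2',\bh,s_2)\,\overline{\Theta_{\alpha^*_{\mu_2}(\bar s_2)}(\mu_1',\bh,\bar s_1)} .
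\end{equation}

Choose a smooth $0\le\beta\le1$ that rises from $0$ to $1$ on $[\frac E{100},\frac E{100}+1]$, equals $1$ up to $\ell$, and falls to $0$ on $[\ell,2\ell]$ with derivatives $O(1/\ell)$. Write $\Theta=\Theta^++\Theta^-$, where $\Theta^+$ contains the weight $\beta(\log(c/h))$. In $\ell^2$ over $(\mu,\bh)$, \eqref{block} gives
\[
\|\Theta^+_\alpha\|\ll F\ell\|\alpha\|\quad(\Re s=0),\qquad\|\Theta^-_\alpha\|\ll Fe^{3E/500}\|\alpha\|\quad(\Re s=\tfrac35).
\]
Move the last argument of each $\Theta^+$ to the line $0$. The terms containing a $\Theta^-$ are then $\ll D^{O(1)}e^{3E/500-E/10}\ll1$.

The remaining term involves only $h\le Ce^{-E/100}$. For any smooth array $b'$ on these states, with $\|b'\|_0$ and $\|b'\|_{1/10}$ finite, Leibniz's rule gives
\[
\|\beta b'\|_0\le(1+O(1/\ell))\|b'\|_0+O(e^{E/1000}\|b'\|_{1/10}),\qquad\|\beta b'\|_{1/10}\ll\|b'\|_{1/10}.
\]
Put $\sigma_0=0$ and $\sigma_1=\frac1{10}$. It follows that
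\[
\|X(\beta b')\|^2\le\Delta'\sum_{i=0,1}\gamma_i^2\|b'\|_{\sigma_i}^2,\qquad\gamma_0=1+O(1/\ell),\quad\gamma_1\ll e^{(E-E')/10}.
\]
Thus $b'\mapsto X(\beta b')$ is a bounded map on a subspace of the direct sum of two weighted $L^2$ spaces. Extend it by zero on the orthogonal complement and take the adjoint. We obtain linear maps $\alpha\mapsto\Theta^i_\alpha$ such that
\[
\frac1{4\pi^2}\sum_{\mu,\bh}\int|\Theta^i_\alpha(\mu,\bh,\sigma_i+it)|^2\frac{dt}{(1+t^2)^{10}}\le\gamma_i^2\Delta'\|\alpha\|^2
\]
and
\[
\int_{(0)}\varphi\,\Theta^+_\alpha\,ds=\sum_{i=0,1}\int_{(\sigma_i)}\varphi\,\Theta^i_\alpha\,ds
\]
for every $\varphi$ that is holomorphic and rapidly decreasing in $0\le\Re s\le\frac1{10}$.

Apply this identity to the first factor of \eqref{form} in the variable $s_2$. Then apply it to the second factor in the variable $s_1$; linearity in $\alpha$ preserves the holomorphy that this requires. We get four terms, with $\Re s_2=\sigma_i$ and $\Re s_1=\sigma_j$. Use Cauchy's inequality with the weight $(1+t_1^2)^{10}(1+t_2^2)^{-10}$ and its reciprocal. The term $(i,j)$ is at most
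\[
\Delta'\,\gamma_i\|b\|_{\sigma_i}\,\gamma_j\|b\|_{\sigma_j}\sup_{\bh,\ \Re w=\sigma_i+\sigma_j}\|\cR_\bh(w)\| .
\]
Since $\|b\|_0\le1$ and $\gamma_1\|b\|_{1/10}\ll e^{-E'/10}$, Lemma \ref{exchange} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{sieve}}

We prove the dual inequality, with coefficients $\beta_{\psi,c}$. Take $\xi=1$ and $b_{(\psi,1)}(\bc,x)=\beta_{\psi,c}\psi(c)W(x-\log(A/c))$, where $W$ is smooth, supported on $[-1,1]$ and equal to $1$ on $[0,\log2]$. Then $[b]_{\log Y}^2\ll\sum|\beta_{\psi,c}|^2$. For odd square-free $a\sim A$,
\[
(Xb)(\ba)=a^{-1/2}\sum_{\psi,c}\beta_{\psi,c}\psi(a)\Big(\frac ac\Big).
\]
So it suffices to bound $\Delta(e^\ell,\log Y)$.

Suppose that $\log Y\ge\sqrt\ell\log\ell$. Apply Lemma \ref{step} repeatedly to all pairs, with $F_1=1$ and $E'=10\log\ell$. We reach $C<1$ within $200\ell/\log Y+1$ steps, and $E$ stays above $\frac12\log Y$. Each step multiplies by $1+O(1/\ell)$ and adds $O(1)$. Hence $\Delta\ll\ell/\log Y$.

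In general take $F_1=\ell^{50}$. There are at most $F_1^2$ characters of conductor below $F_1$. By greedy colouring of the values of $\psi^2$, we can split $\cX(F,\ell)$ into $O(F_1^2)$ sets $\cX$ in which $\psi_1^2\ne\psi_2^2$ implies $\ff^*\ge F_1$. In each set, only $O(F^{1/10})$ modes share a value of $\psi^2$. By \eqref{single}, the pairs with $\psi_1^2=\psi_2^2$ contribute $O(F^{1/10}\ell)$. Apply Lemma \ref{step} to the other pairs, with $E'=0$. After at most $\ell$ steps we obtain $\Delta\ll F^{1/10}\ell^2$. Summing over the sets $\cX$ proves the theorem. \qed

\section{The second twisted moment}

We return to $\ell=\log q$. We want the function $\phi$ in \eqref{pet} to satisfy
\begin{equation}\label{phi}
x^j\phi^{(j)}(x)\ll_jx^3\quad(x\le1),\qquad\phi(x)=x^{-1/2}\sum_\pm e^{\pm ix}\phi_\pm(x)\quad(x\ge1),
\end{equation}
with $x^j\phi_\pm^{(j)}(x)\ll_j1$. This holds if $k\ge4$.

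If $k=2$ we add Kuznetsov's formula \cite[\S16.3]{ik} for a test function $h$. Its kernel is a constant times $\int J_{2it}(x)h(t)t\,dt/\cosh\pi t$. Shifting the contour shows that this is a non-zero constant times $h(i/2)J_1(x)$, plus $O(x^3)$. The functions $e^{-t^2}$ and $(t^2+\frac1{16})e^{-t^2}$ are non-negative on the spectrum, by Selberg's bound, and have opposite signs at $i/2$. So a positive multiple of one of them cancels $J_1$. We let $\phi$ be the total kernel, which satisfies \eqref{phi}.

Let $Q$ be the square of a real polynomial. By positivity and the Hecke relations,
\begin{equation}\label{pos}
\sumh L_\Omega(f)^2Q(f)\le O\big(\E[L_\Omega^2Q]\big)+\cO(Q).
\end{equation}
Here $\cO$ is the linear functional given by the Kloosterman sums in \eqref{pet}, applied with $m$ running over the series $L_\Omega$ and $n$ over the series $L_\Omega Q$.

For an interval $I_j$ put $P_j=\sum_{p\in I_j}U_p/\sqrt p$. Let $2\le V_j\le\Lambda$ satisfy $|V_j-\sum_{p\in I_j}1/p|\le1$. Call a polynomial $F_j(x)$ in one variable \emph{admissible} if
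\[
F_j(x)=\int e^{zx}\,d(\mu_j+\mu_j')(z)
\]
for complex measures supported in $|z|\le16V_j$, where $\mu_j$ lies on $\Re z=-2$ and has mass $O(V_j^4)$, and $\mu'_j$ has mass $O(V_j^4e^{-V_j^4})$.

\begin{theorem}\label{second}
There are absolute constants $A_0,\delta_1>0$ with the following properties.

\textup{(i)} Let $\Lambda^2\le H\le\ell/2$ and $Y=e^H$. Suppose that, for every $J$,
\begin{equation}\label{Om}
\Omega(u)\ll_JH^2Y^{-\Re u}(1+H|u|)^{-J}\qquad(\Re u\ge1/\ell).
\end{equation}
Let $Q=U_r\prod_jF_j(P_j)$, where $r\le\ell$ is odd, the $F_j$ are admissible, and the $I_j$ are $O(\log\Lambda)$ disjoint intervals in $(\ell^{A_0},Y]$. Suppose that the length of $Q$ and the sum of the moduli of its coefficients are at most $Y^{\delta_1}$. Then
\[
\cO(Q)\ll1+r^2\ell H^3\exp\Big(-6\sum_jV_j+O(\log^2\Lambda)\Big).
\]

\textup{(ii)} If $\Omega(u)\ll\Lambda^4$ for $\Re u>0$, then $\cO(1)\ll\ell\Lambda^{O(1)}$.
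\end{theorem}

\subsection{Mean values of Dirichlet $L$-functions}

\begin{lemma}\label{mean}
Let $\xi$ be primitive of conductor $q'\le q^2$, with $q\mid q'$. Let $s=\hf+it$, and let $c$ be coprime to the conductors of the other characters that occur.

\textup{(a)} For $C\ge1$,
\[
\sumb_{c\sim C}|L(s,\xi\chi_c)|^2\ll(\log qC)^{O(1)}(C+\sqrt{q'C})\br t^{3/5}.
\]

\textup{(b)} If $q'\le8q\ell$, then
\[
\sumb_{c\le qe^{-\Lambda^2}}\frac{|L(s,\xi\chi_c)|^2}{\sqrt{q'c}}\ll\Lambda^{O(1)}\br t^{2/3}.
\]

\textup{(c)} If $\xi$ is real, $q'\le8q$ and $C\ge\sqrt q$, then
\[
\int_T^{T+1}\Big(\sumb_{c\sim C}|L(s,\xi\chi_c)|^2\Big)^{1/2}dt\ll(\log\log C)^{O(1)}\big(\sqrt{C\log C}+(qC)^{1/4}\big)\br T^{1/3}.
\]

\textup{(d)} If $q'\le8q\ell$, $Y\ge e^{\Lambda^2}$, $1\le C\le q/Y$ and $F\le Y^{\delta_1}$, with $\delta_1$ small, then
\[
\sum_{\psi\in\cX(F,3\ell)}\ \sumb_{c\sim C}|L(s,\xi\psi\chi_c)|^2\ll\ell^{O(1)}F^{3/5}\sqrt{q'C}\,\br t^{3/5}.
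\]
\end{lemma}

\begin{proof}
Let $\chi\ne1$ be primitive, and let $e$ be odd, square-free and coprime to $\ff_\chi$. Put
\begin{align*}
L(s,\chi;e)&=L(s,\chi)\prod_{p\mid e}(1-\chi(p)p^{-s})(1-\chi(p)p^{1-s})\\
&=\frac{L^{(2e\ff_\chi)}(2s,\chi^2)}{1-\chi(2)2^{-s}}\sumb_n\frac{\chi(n)\varrho_e(n)}{n^s},
\end{align*}
the second line being valid for $\Re s>1$. This has the usual functional equation with conductor $\ff_\chi e^2$. Let $\cQ\ge\ff_\chi e^2\br t$, and partition the values of $n$ into intervals $I$. Using a separate line $\sigma_I>0$ for each, the approximate functional equation gives
\begin{multline}\label{afe}
|L(s,\chi;e)|\ll\sum_I\cQ^{\sigma_I/2}\int_{(\sigma_I)}|L^{(2e\ff_\chi)}(2s+2w,\chi^2)|\\
\times\Big|\sumb_{n\in I}\frac{\chi(n)\varrho_e(n)}{n^{s+w}}\Big|\frac{e^{-|w|}}{|w|}|dw| .
\end{multline}
Take an initial interval $n<A_1$, with $\sigma_I=1/\log\cQ$. Beyond it take dyadic intervals $n\sim A$, with $\sigma_I=\frac14$ if $A\le\sqrt\cQ$ and $\sigma_I=2$ otherwise. If the large sieve constant for $n\sim A$ is $O(\Delta A)$, then by Minkowski's inequality the dyadic intervals contribute $O(\Delta\sqrt\cQ)$ to the sum of squares.

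For (a), take $e=1$ and $A_1=C$, and use \eqref{pseudo}.

For (d), take $A_1=2CY^{1/10}$. Treating each $\psi$ separately, the initial interval contributes $\ll(\log\cQ)^{O(1)}F^2CY^{1/10}$, which is acceptable. For $A_1\le A\le q^3$ use Theorem \ref{sieve}, with $3\ell$ and $Y^{1/10}$ in place of $\ell$ and $Y$. For $A>q^3$ treat each $\psi$ separately; the loss $F^2\le A^{1/100}$ is acceptable.

For (c), take $A_1=C$. We claim that for $|\alpha_n|\le n^{-1/2}$,
\[
\sumb_{c\sim C}\Big|\sumb_{n<C}\alpha_n\Big(\frac nc\Big)\Big|^2\ll C\log C\,(\log\log C)^2 .
\]
Let $J_0=\sqrt{\log C}\log\log C$. The terms with $\log(C/n)\le J_0$ contribute $O(CJ_0^2)$ by \eqref{pseudo}. For $J\ge J_0$, the terms with $\log(C/n)\sim J$ have $\sum|\alpha_n|^2\ll J$. They contribute $O(C\log C)$ by reciprocity and the dual of the last assertion of Theorem \ref{sieve}, with $F=1$. This proves the claim. The factor $L(2s+2w,\chi^2)$ in \eqref{afe} is $\ll|\zeta(2s+2w)|\log\log\cQ$, and integration over $t$ and $w$ gives (c).

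In (b) we may assume $\br t\le\ell^{O(1)}$, by (a). We first show that
\begin{equation}\label{amp}
\sumb_{\substack{ce^2\sim q,\ (e,q'c)=1\\c\le qe^{-\Lambda^2}}}\frac{|L(s,\xi\chi_c;e)|^2}{\sigma_1(e)}\ll\Lambda^{O(1)}\sqrt{qq'\br t}.
\end{equation}
Take $A_1=q\exp(-\Lambda^2)$. For $A>q$ use \eqref{pseudo} as above. For each of the $O(\Lambda^2)$ intervals with $A_1\le A\le q$, use \eqref{pseudo} with $\sigma_I=\Lambda^{-2}$; each contributes $\Lambda^{O(1)}q$. In the initial interval write $\varrho_e(n)=\sum_{d\mid(e,n)}\mu(d)\sigma_1(d)$. Cauchy's inequality in $d$ and the case $e=1$ of \eqref{pseudo} bound the part $c\sim C$ by
\[
\ell^{O(1)}\sum_{d\ll\sqrt{q/C}}\tau(d)\Big(C+\frac{A_1}d\Big)\ll\ell^{O(1)}(\sqrt{qC}+A_1),
\]
where $\tau(d)$ is the divisor function. This proves \eqref{amp}.

On the other hand,
\[
|L(s,\chi;e)|^2=e\,|L(s,\chi)|^2\prod_{p\mid e}|1-\chi(p)p^{-s}|^4.
\]
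This is $\gg\sigma_1(e)|L(s,\chi)|^2$ if $e\le q$ has no prime factor below $\ell^2$. By the fundamental lemma of the sieve there are $\gg\sqrt{q/c}/\Lambda$ such $e$ with $ce^2\sim q$. All but $O(\sqrt{q/c}/\ell)$ of them are square-free and coprime to $q'c$. So \eqref{amp} implies (b).
\end{proof}

\subsection{A Mellin transform}

For $0<\Re u\le1.1$ put
\[
I_u(y)=\int_0^\infty x^{-1/2-u}\phi(x)\cos(xy)\,dx .
\]
Decompose dyadically in $x$ and integrate by parts, using \eqref{phi}. Up to a factor $\br u^{O_j(1)}$, this gives
\begin{equation}\label{I}
I_u^{(j)}(y)\ll|y-1|^{-j-\epsilon}\quad(0\le y\le2),\qquad I_u^{(j)}(y)\ll y^{\Re u-7/2-j}\quad(y\ge2).
\end{equation}
Let $0<\Re u_1\le\Re u_2\le2.2$ with $\Re u_1\le1.1$. For $a>0$, $\pm b>0$ and $n=|a-b|/4$ we claim that
\begin{equation}\label{mel}
\frac{(4\pi n)^{u_1-1/2}}{n^{1/2+u_2}}I_{u_1}\Big(\frac{a+b}{a-b}\Big)=\int_{\mathbb R}\frac{K_\pm(\tau)\,d\tau}{a^{s_1}|b|^{s_2}},\qquad s_{1},s_2=\frac{1+u_2-u_1}2\pm i\tau,
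\end{equation}
where $K_\pm$ is holomorphic in $u_1,u_2$ and
\begin{equation}\label{K}
K_\pm(\tau)\ll(\br{u_1}\br{u_2})^{O(1)}\br\tau^{\Re u_2-7/2}.
\end{equation}
Indeed, after multiplication by $|ab|^{(1+u_2-u_1)/2}$ the left side is a function of $x=\log|a/b|$. By \eqref{I}, it and its derivatives decay exponentially. It is smooth except at $a=b$, where its $j$th derivative is $O(|x|^{5/2-\Re u_2-j})$. Fourier inversion proves the claim.

\subsection{Proof of Theorem \ref{second}: the dual sum}

Write
\[
U_r\sum_n\frac{U_n}{n^{1/2+u_2}}=\sum_n\frac{\gamma_r(n)U_n}{n^{1/2+u_2}}.
\]
By \eqref{hecke}, $\gamma_r(n)$ depends only on $(n,r)$ and is the product of the local factors
\begin{equation}\label{gam}
\gamma_{p^j}(p^l)=\sum_{|l-j|\le i\le l+j}p^{(l-i)(1/2+u_2)}.
\end{equation}
Apply Poisson summation in $m$, using \eqref{kl}. We obtain
\[
\cO(U_r)=\frac1{(2\pi i)^2}\iint q^{u_1+u_2}g(u_1)\Omega(u_1)g(u_2)\Omega(u_2)\,\mathcal S\,du_1du_2,
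\]
where $\Re u_1=1.1$, $\Re u_2=2.2$ and
\[
\mathcal S=\sum_{n\ge1}\sum_{t\in\mathbb Z}\gamma_r(n)\frac{(4\pi n)^{u_1-1/2}}{n^{1/2+u_2}}I_{u_1}\Big(\frac t{2n}\Big)\sum_{q\mid c}\frac{\nu_c(t^2-4n^2)}{c^{1/2+u_1}} .
\]
Everything converges absolutely, both before and after Poisson summation.

We have $\nu_c(0)=\varphi(\sqrt c)$ if $c$ is a square, and $\nu_c(0)=0$ otherwise. For the terms $t=\pm2n$, move $u_2$ to $\Re u_2=1.1+1/\ell$. They then contribute $O(\ell r^{O(1)}q^{-2.2})$ to $\mathcal S$, which is acceptable in both (i) and (ii).

In the other terms put $a=t+2n$ and $b=t-2n$. By symmetry we may sum over $a>0$, $b\ne0$, $a\equiv b\bmod4$, with $n=|a-b|/4$. Insert \eqref{mel}, which vanishes at $a=b$. By \eqref{nu}, the terms with $q^2\mid c$ contribute $O(r^{O(1)}q^{-4})$ to $\mathcal S$, up to powers of $\br{u_i}$. This is negligible, so we assume $q\,\|\,c$.

The coefficient of $a^{-s_1}|b|^{-s_2}$ is now a product over $p$ of the functions
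\[
\mathcal F_p(a,b)=\gamma_{p^j}(a-b)\sum_{l\ge0}\nu_{p^l}(ab)p^{-l(1/2+u_1)},\qquad p^j\,\|\,r .
\]
At $p=2$ we include the condition $4\mid a-b$, and at $p=q$ we keep only $l=1$. Each $\mathcal F_p$ is unchanged when $a$ and $b$ are multiplied by the same $p$-adic unit. Expand it in characters of the unit part of $a/b$. The remaining part of $\mathcal S$ becomes
\begin{equation}\label{dual}
\sum_\omega\int\big(K_+(\tau)+\omega(-1)K_-(\tau)\big)E(U_r)\,d\tau,\qquad E(U_r)=\prod_pE_p(U_{p^j}),
\end{equation}
where $\omega$ runs over primitive characters and
\[
E_p(U_{p^j})=\sum_{i_1,i_2\ge0}x_1^{i_1}x_2^{i_2}\int_{\mathbb Z_p^\times}\mathcal F_p(p^{i_1}\varepsilon,p^{i_2})\bar\omega_p(\varepsilon)\,d\varepsilon .
\]
Here $x_1=\omega^\circ(p)p^{-s_1}$, $x_2=\bar\omega^\circ(p)p^{-s_2}$, and the measure has mass one. We extend $E$ and $E_p$ linearly.

\subsection{Proof of Theorem \ref{second}: the local factors}

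Let $\Re s_i\ge\hf$ and $\Re u_1\ge0$. For odd $p$, \eqref{nu} gives
\[
E_p(1)=\begin{cases}\dfrac{1+p^{-2u_1}(x_1^2+x_1x_2+x_2^2)+O(p^{-3/2})}{(1-x_1)(1-x_2)}&\omega_p=1,\ p\ne q,\\[6pt]p^{-1/2-u_1}(1+O(1/p))&\omega_p=\chi_p,\\0&\text{otherwise}.\end{cases}
\]
Also $E_2(1)\ll1$, and it vanishes unless the conductor of $\omega_2$ divides $8$.

By \eqref{gam}, the mean of $|\gamma_{p^j}(p^{i_1}\varepsilon-p^{i_2})|$ is $\ll(j+1)^2p^{\min(i_1,i_2,j)+j(\Re u_2-1/2)}$. Hence, for $j\ge1$,
\begin{equation}\label{Ej}
E_p(U_{p^j})\ll j^{O(1)}p^{j(\Re u_2-1/2)},
\end{equation}
and this vanishes if the conductor of $\omega_p$ exceeds $p^j$.

We need more precision when $j=1$, $\omega_p=1$, $p<q$ and $\Re u_1=\Re u_2=1/\ell$. We have
\[
\gamma_p(n)=p^{-1/2-u_2}+(p^{1/2+u_2}+1)1_{p\mid n}.
\]
The condition $p\mid a-b$ contributes $p^{-1}+x_1x_2+p^{-2u_1}x_1x_2+O(p^{-3/2})$. The three main terms come from $(i_1,i_2,l)=(0,0,0)$, $(1,1,0)$ and $(1,1,2)$. Therefore
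\begin{equation}\label{E1}
E_p(U_p)=\frac{\varpi_p}{\sqrt p}+O\Big(\frac1p\Big),\qquad\varpi_p=p^{u_1}+p^{-u_1}+p^{u_2}+p^{-u_2}.
\end{equation}
The diagonal has only two terms in place of these four. This is why the mollifier acts more strongly on the off-diagonal.

Let $Q$ be as in the theorem. Every $\omega$ that occurs has the form $\xi\psi\chi_c$, with coprime conductors. Here $\xi$ is the part at the primes dividing $2qr$, and its conductor divides $8qr$ and is divisible by $q$. Also $\psi\in\cX(Y^{\delta_1},3\ell)$ is ramified only in the $I_j$, and $c$ is odd and square-free. Put $v=u_1+u_2$ and
\[
\mathcal Z=L(s_1,\omega)L(s_2,\bar\omega)\,\zeta(1+v)L(1+v+2i\tau,\omega^2)L(1+v-2i\tau,\bar\omega^2).
\]
The formulas above continue $E(U_n)$ to $\Re u_2\ge\Re u_1>0$, with
\begin{equation}\label{crude}
E(U_n)\ll n^{O(1)}(\log\log qc)^{O(1)}(qc)^{-1/2-\Re u_1}|\mathcal Z| .
\end{equation}

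For $c\le q$ and $\Re u_i=1/\ell$ we claim the sharper bound
\begin{equation}\label{sharp}
E(Q)\ll r^{1/2}\frac{|\mathcal Z|}{\sqrt{qc}}(2+H|u_1|+H|u_2|)^{O(1)}\exp\Big(-6\sum V_j+O(\log^2\Lambda)\Big).
\end{equation}
To see this, let $p\in I_j$ and $|z|\le16\Lambda$. In the expansion of $e^{zU_p/\sqrt p}$, the coefficient of $U_{p^i}$ is $O((3|z|/\sqrt p)^i)$. The first two coefficients are $1+z^2/(2p)+O(\Lambda^3p^{-3/2})$ and $z/\sqrt p+O(\Lambda^2/p)$. By \eqref{Ej} and \eqref{E1},
\[
\frac{E_p(e^{zU_p/\sqrt p})}{E_p(1)}=\begin{cases}1+(z^2/2+z\varpi_p)/p+O(\Lambda^3p^{-3/2})&\omega_p=1,\\1+O(\Lambda/\sqrt p)&\omega_p=\chi_p,\end{cases}
\]
while $|E_p(e^{zU_p/\sqrt p})|\le p^{-9n/10}$ if $p^n\,\|\,\ff_\psi$. Since $p>\ell^{A_0}$ and $c\ff_\psi$ has $O(\ell)$ prime factors,
\[
E\Big(U_r\prod_je^{z_jP_j}\Big)\ll\frac{r^{1/2}\Lambda^{O(1)}}{\ff_\psi^{9/10}}\frac{|\mathcal Z|}{\sqrt{qc}}\prod_j\exp\Big(\Re\sum_{p\in I_j}\frac{z_j^2/2+z_j\varpi_p}p\Big).
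\]
We have
\[
\sum_{p\le Y}\frac{|\Im\varpi_p|}p\ll1,\qquad\sum_{p\le Y}\frac{|\varpi_p-4|}p\ll\log(2+H|u_1|+H|u_2|).
\]
On $\Re z_j=-2$ the $j$th exponent is thus at most $-6V_j+2\sum_{I_j}|\varpi_p-4|/p+O(1)$. On the support of $\mu_j'$ it is $O(V_j^3)$, which the mass of $\mu'_j$ outweighs. Integration over the $z_j$ proves \eqref{sharp}, with the extra factor $\ff_\psi^{-9/10}$.

\subsection{Proof of Theorem \ref{second}: completing the estimate}

By \eqref{K}, \eqref{crude} and the convexity bound, we may move $u_2$ in \eqref{dual} to $\Re u_2=1.1$. For each $\omega$ we may then move both variables to any line $\Re u_i=\sigma\in(0,1.1]$. This keeps $\Re s_i=\hf$, and $|q^{v}(qc)^{-u_1}|=(q/c)^\sigma$.

We prove (i). For $c>q/Y$ take $\sigma=\frac34$. By \eqref{Om}, \eqref{crude} and Lemma \ref{mean}(a), these terms contribute
\[
\ll Y^{O(\delta_1)-3/2}\sum_{\substack{C\gg q/Y\\\text{dyadic}}}\Big(\frac qC\Big)^{3/4}\Big(1+\sqrt{C/q}\Big)(\log qC)^{O(1)}\ll1 .
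\]

For $c\le q/Y$ take $\sigma=1/\ell$ and use \eqref{sharp}. Suppose first that $\psi=1$. There are $O(r)$ characters $\xi$. For each, Lemma \ref{mean}(b) gives
\[
\sumb_c\frac{|L(s_1,\omega)L(s_2,\bar\omega)|}{\sqrt{qc}}\ll r^{1/2}\Lambda^{O(1)}(\br{s_1}\br{s_2})^{1/3}.
\]
The conductor of $\omega^2$ is at most $\ell$. So each of the other three factors of $\mathcal Z$, at height $t$, is $\ll\log(\ell\br t)+(|t|+1/\ell)^{-1}$. By \eqref{K}, the integral over $\tau$ then costs a factor $\ell$. By \eqref{Om}, the integral over $u_1,u_2$ costs $H^3\Lambda^{O(1)}$. This gives the bound in (i).

If $\psi\ne1$, then $\ff_\psi>\ell^{A_0}$. Bound the three factors by $O(\ell^3)$ and use Lemma \ref{mean}(d). The characters with $\ff_\psi\sim F$ contribute at most $\ell^{O(1)}F^{3/5-9/10}$ times the bound just obtained. The exponent of $\ell$ does not depend on $A_0$, so the sum over $F$ is acceptable for large $A_0$.

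In (ii) we have $r=1$, $\psi=1$ and $\xi$ real. For $c\le q\exp(-\Lambda^2)$ argue as above, using \eqref{crude}. For $q\exp(-\Lambda^2)<c\le q$ take $\sigma=\Lambda^{-2}$, and for $c>q$ take $\sigma=\frac34$. The three zeta factors are then $\Lambda^{O(1)}$. Use $\Im s_1$, $\Im s_2$, $\Im u_1$ as the variables of integration. By Cauchy's inequality and Lemma \ref{mean}(c), the terms $c\sim C$ contribute
\[
\ll(\log\log C)^{O(1)}(q/C)^\sigma\big(1+\sqrt{C/q}\,\log C\big).
\]
The sum over dyadic $C$ is $\ll\ell\Lambda^{O(1)}$. \qed

\section{Choosing the mollifier}

We choose, in this order, a large constant $C_0$, a large constant $C_1$, and small constants $\delta_0$ and $\delta$. Put $V_*=C_0^3$. We use two ranges of primes:
\[
V_*<\log\log p\le\log(\delta_0\Lambda)\qquad\text{and}\qquad\log(A_0\Lambda)<\log\log p\le\Lambda+\log\delta .
\]
We call them small and large. The gap between them has bounded length in $\log\log p$.

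Divide each range into intervals $I_j$ whose lengths $V_j$, in the variable $\log\log p$, are $V_*,\lambda V_*,\lambda^2V_*,\dots$ as one goes from either end to the middle. For large $q$ this is possible with some $\lambda\in[1.01,1.02]$. There are $O(\log\Lambda)$ intervals, and $V_j$ is at most $V_*$ plus $0.02$ times the distance from $I_j$ to the nearer end. By Mertens' theorem the differences $V_j-\sum_{I_j}1/p$ are small, and the sum of their moduli is bounded.

Call one of the two middle intervals of the large range \emph{special}. Define the barrier by
\[
\theta_j=\begin{cases}-C_1\sqrt\Lambda&I_j\text{ special},\\C_0V_j^{1/2}\min(V_j,\Lambda/V_j)^{1/6}&\text{otherwise}.\end{cases}
\]
Then $\theta_j\le C_0V_j^{2/3}\le V_j$. Summing geometric series over the non-special intervals gives
\begin{equation}\label{theta}
\sum\theta_j\ll C_0\sqrt\Lambda,\qquad\sum V_j/\theta_j^2\ll C_0^{-2}.
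\end{equation}
Let
\[
S_j(x)=\frac1{\sqrt\pi}\int_{-\theta_j}^{V_j}e^{-(x-y)^2}dy=\int_{\mathbb R}\hat S_j(y)e^{ixy}dy .
\]
Then $0\le S_j\le1$, $|\hat S_j(y)|\le V_je^{-y^2/4}$ and $e^{-x}S_j(x)^2\le e^{\theta_j+1/8}$. With $n_j=\lceil V_j^4\rceil$, define
\[
m_j(x)=\int_{-V_j}^{V_j}\hat S_j(y)\sum_{n\le n_j}\frac{((iy-\frac12)x)^n}{n!}\,dy,\qquad M_j=m_j(P_j)^2,\qquad M=\prod_jM_j .
\]
Thus $M\ge0$. We shall show that
\[
\mathcal M_1=\sumh L(\hf,\sym f)M(f)\gg\sqrt\ell,\qquad\mathcal M_{4/3}=\sumh|L(\hf,\sym f)M(f)|^{4/3}\ll\ell^{2/3}.
\]

\subsection{Properties of the mollifier}

Cauchy's formula gives
\[
\sum_{n\le n_j}\frac{(\zeta x)^n}{n!}=e^{\zeta x}-\frac1{2\pi i}\int_{|z|=4V_j}e^{zx}\Big(\frac\zeta z\Big)^{n_j+1}\frac{dz}{z-\zeta}.
\]
In our case $|\zeta/z|\le\frac13$. Taking the fourfold convolution of the resulting measure shows that $m_j^4$ is admissible. The formula also gives
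\[
m_j(x)-e^{-x/2}S_j(x)\ll V_je^{-V_j^2/4}e^{|x|}+V_je^{-V_j^4}e^{4V_j|x|}.
\]
By Hoeffding's inequality, $\E e^{zP_j}\le e^{3z^2V_j}$ for real $z$. So for large $C_0$, in $L^8$ of the Sato--Tate measure,
\begin{equation}\label{approx}
\|M_j-e^{-P_j}S_j(P_j)^2\|\le e^{-V_j^2/5},\qquad\|M_j\|\le2e^{\theta_j}.
\end{equation}
By \eqref{theta} and orthonormality, the first four powers of any product of distinct $M_j$ have coefficients with $\sum|x_r|^2\le\ell^{o(1)}$.

Suppose that $I_j$ ends at $\log\log p=t$. The product of $M_j$ and all lower factors in the same range has length at most
\begin{equation}\label{length}
\exp(O(V_j^4e^t)).
\end{equation}
Thus $M$ has length $q^{O(\delta)}$. We fix $\delta_0$ so that the square of the product of the small factors has $\sum|x_r|r^2\le\ell^{1/10}$ and length at most $\ell$.

Let $M''$ be any product of distinct $M_j$. By positivity, \eqref{pet}, Weil's bound and \eqref{approx}, if $\delta$ is small then
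\begin{equation}\label{outer}
\Big(\sumh M''(f)^4\Big)^{1/4}\ll\prod_{M_j\text{ in }M''}2e^{\theta_j}.
\end{equation}
Using \eqref{theta}, we fix $C_1$ so that this is $\ll e^{-\sqrt\Lambda}$ whenever $M''$ contains the special factor.

Finally put $\cD_p(u)=\sum_iU_{p^i}p^{-i(1/2+u)}$ and $\cD_j=\prod_{p\in I_j}\cD_p$. When $|p^{-u}|\le3$,
\[
\log\cD_p(u)=U_pp^{-1/2-u}+(U_{p^2}-\hf U_p^2)p^{-1-2u}+O(p^{-3/2}).
\]
Hence $\E|\cD_j(u)|^8\le e^{O(V_j)}$, and for $a=1,2$,
\begin{equation}\label{euler}
\E\,|\cD_p(u)|^ae^{-aU_p/\sqrt p}=1-\frac a{2p}+O\Big(\frac{\min(1,|u|\log p)}p+\frac1{p^{3/2}}\Big).
\end{equation}
By H\"older's inequality, the error in \eqref{approx} changes the expectations over $I_j$ below by $O(e^{-V_j^2/6})$. This is negligible even after multiplying over all $j$.

\subsection{Bounding $\mathcal M_1$ from below}

Let $m(u)=\prod_j\E[M_j\cD_j(u)]$ and $V=\sum V_j$. If $M=\sum x_rU_r$, then $m(u)=\sum x_rr^{-1/2-u}$. Apply Theorem \ref{first} and move the line to $\Re u=-\frac14$. For small $\delta$ we obtain
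\[
\mathcal M_1=g(0)\big((\ell+O(1))m(0)+m'(0)\big)+O(q^{-1/10}).
\]
By \eqref{euler}, $m(u)\ll e^{-V/2}$ for $|u|\le1/(\delta\ell)$. Cauchy's estimate gives $m'(0)\ll\delta\ell e^{-V/2}$.

For a lower bound on $m(0)$, weight the Sato--Tate measure by the positive function $\cD_j(0)e^{-P_j}$ and normalize it. The $U_p$ remain independent, with mean $O(1/p)$ and variance $1+O(1/p)$. So $P_j$ has mean $O(1)$ and variance $V_j+O(1)$. If $I_j$ is not special, Chebyshev's inequality shows that $S_j(P_j)^2$ has mean at least $1-O(V_j/\theta_j^2)$. The special interval has $V_j\asymp\Lambda$, so there the mean is $\gg1$ by the central limit theorem. By \eqref{theta} and \eqref{euler}, $m(0)\gg e^{-V/2}$.

For large $q$ these implied constants do not depend on $\delta$. We fix $\delta$ so that $|m'(0)|\le\frac12\ell m(0)$. Since $V\le\Lambda$, we obtain $\mathcal M_1\gg\sqrt\ell$.

\subsection{Bounding $\mathcal M_{4/3}$}

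Choose a real smooth $\rho$, supported in $(1,2)$, with $\int\rho(x)dx=1$ and $\int x\rho(x)dx=0$. Put $\eta(z)=\int\rho(x)e^{-xz}dx$, so that $\eta(z)=1+O(|z|^2)$ near $0$. Let $H$ run over the numbers $2^i\Lambda^2\le\ell/2$ with $i\ge0$. Then $u^{-2}=\Omega_*+\sum_H\Omega_H$, where
\[
\Omega_*(u)=\frac{1-\eta(\Lambda^2u)}{u^2},\qquad\Omega_H(u)=\frac{\eta(Hu)-\eta(2Hu)}{u^2},
\]
and $\eta(2Hu)$ is omitted for the largest $H$. Each $\Omega_H$ satisfies \eqref{Om}, and $\Omega_*\ll\Lambda^4$. Correspondingly,
\[
L(\hf,\sym f)=L_*(f)+\sum_HL_H(f).
\]
Write $\|\cdot\|_p$ for the norms with respect to $\sumh$. For any factorization $M=M'M''$,
\begin{equation}\label{holder}
\|L_HM\|_{4/3}\le\|L_HM'\|_2\|M''\|_4 .
\end{equation}

For $L_*$ take $M'=1$. Parseval's formula gives $\E L_*^2\ll\Lambda^{O(1)}$. So \eqref{pos}, Theorem \ref{second}(ii) and \eqref{outer} give
\[
\|L_*M\|_{4/3}\ll\sqrt\ell\,\Lambda^{O(1)}e^{-\sqrt\Lambda}.
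\]

For $L_H$ we first bound the diagonal. Let $M'$ be a product of factors $M_j$ whose primes are at most $e^H$, and let $V'$ be the sum of their $V_j$. With $v=u_1+u_2$, the expectation $\E[L_H^2M'^2]$ is the double integral, over $\Re u_i=1/\ell$, of
\[
\frac{q^vg(u_1)\Omega_H(u_1)g(u_2)\Omega_H(u_2)}{(2\pi i)^2}\,\zeta(1+v)\prod_j\Big(\E[\cD_j(u_1)\cD_j(u_2)M_j^2]\prod_{p\in I_j}(1-p^{-1-v})\Big).
\]
By \eqref{euler}, the product over $j$ is $\ll e^{-2V'}(2+H|u_1|+H|u_2|)^{O(1)}$. Therefore
\begin{equation}\label{diag}
\E[L_H^2M'^2]\ll H^3e^{-2V'}\log(2\ell/H).
\end{equation}

Now put $h=\log H$ and $T=\Lambda-h$. Let $t\le h$ be the largest division point of the large range such that the product of the large $M_j^2$ below $t$ has length at most $e^{\delta_1H/2}$. The lower end of the range always qualifies. If $t$ is the upper end, then $h-t\ll1$. Otherwise \eqref{length} gives $h-t\le V_j+4\log V_j+O(1)$, where $I_j$ is the next interval. In either case
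\begin{equation}\label{cut}
h-t\le\tfrac1{20}\min(h,T)+O(1).
\end{equation}
The large intervals below $t$ have total length $t-O(\log\Lambda)$. For the product of their $M_j^2$, Theorem \ref{second}(i) therefore gives
\begin{equation}\label{off}
\cO\Big(U_r\prod M_j^2\Big)\ll1+r^2\ell\exp\big(-2h+O(\log^2\Lambda)\big).
\end{equation}

Suppose that $h\le\Lambda/3$. Let $M'$ consist of the large factors below $t$. By \eqref{pos}, \eqref{diag} and \eqref{off}, $\|L_HM'\|_2^2\ll\ell\exp(O(\log^2\Lambda))$. The special factor belongs to $M''$. So \eqref{holder} and \eqref{outer} give
\[
\|L_HM\|_{4/3}\ll\sqrt\ell\,e^{-\sqrt\Lambda/2}.
\]
There are $O(\Lambda)$ such $H$.

Suppose that $h>\Lambda/3$. Let $M'$ consist of all the small factors and the large factors below $t$. Then $V'=t-O(1)$. By \eqref{diag}, \eqref{cut}, \eqref{off} and the choice of $\delta_0$,
\[
\|L_HM'\|_2^2\ll\ell(1+T)e^{-9T/10}+\ell^{1/2}.
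\]
The intervals in $M''$ have total length $O(1+T)$. Since $\theta_j\le C_0V_j^{2/3}$, \eqref{outer} gives $\|M''\|_4\le\exp(O((1+T)^{2/3}))$. Hence
\[
\|L_HM\|_{4/3}\ll\sqrt\ell\,e^{-T/3}+\ell^{1/3}.
\]

The values of $T$ are positive and spaced by $\log2$. Summing over all the pieces gives $\|L(\hf,\sym f)M\|_{4/3}\ll\sqrt\ell$, that is, $\mathcal M_{4/3}\ll\ell^{2/3}$.

\subsection{Proportion of non-vanishing}

Let $\mathcal A$ be the set of $f$ with $L(\hf,\sym f)M(f)\ge\frac14\mathcal M_1$. Since $\sumh1\le2$, H\"older's inequality gives
\[
\hf\mathcal M_1\le\mathcal M_{4/3}^{3/4}\Big(\sumh_{f\in\mathcal A}1\Big)^{1/4}.
\]
So $\mathcal A$ has harmonic measure $\gg1$. By \eqref{outer}, $M(f)\le e^{-\sqrt\Lambda/2}$ outside a set of measure $o(1)$. As $M\ge0$, we conclude that $L(\hf,\sym f)\ge\sqrt\ell$ on a set $\mathcal A'$ of harmonic measure $\gg1$.

Finally, the mean of $L(1,\sym f)^{-2}$ over $H_k^*(q)$ is bounded \cite{royer,rw}. By Cauchy's inequality,
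\[
1\ll\Big(\sumh_{f\in\mathcal A'}1\Big)^2\ll\frac{\#\mathcal A'}{q^2}\sum_{f\in H_k^*(q)}L(1,\sym f)^{-2}\ll\frac{\#\mathcal A'}q .
\]
This proves Theorem \ref{main}. \qed

\end{document}
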